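\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Inverse problems for forms on smooth manifolds]{Inverse problems for differential forms on smooth Riemannian manifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth compact connected oriented Riemannian manifold of dimension $n\ge3$ is determined, up to isometry, by the Dirichlet-to-Neumann map of the Hodge Laplacian in any one degree $k$, measured on an arbitrary open subset of the boundary. The same holds for surfaces when $k=1$. This removes real-analyticity from the theorems of Krupchyk, Lassas and Uhlmann. For complete non-compact manifolds we also remove their curvature assumptions, and weaken their spectral assumption to a condition at infinity that cannot be omitted. The main step is a continuation theorem for systems of Laplace type, of any rank and with arbitrary lower order terms.
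\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper concerns the recovery of a smooth Riemannian manifold, including its topology, from measurements of harmonic differential forms on a part of its boundary.

For harmonic functions this is the anisotropic Calder\'on problem. Its real-analytic case was treated in \cite{LeeU,LU,LTU}. For $k$-forms, Joshi and Lionheart \cite{JL} recovered the Taylor series of the metric at the boundary. Krupchyk, Lassas and Uhlmann \cite{KLU} then recovered the manifold, provided that it is real-analytic. Analyticity is also assumed in \cite{GK}, for connection Laplacians, and in \cite{CLLT}, for scalar operators with a potential. Jin and Wang \cite{JW} study a different boundary operator on forms, for metrics that are analytic or have harmonic curvature.

Two recent preprints of OpenAI deal with general smooth metrics on a compact manifold of dimension $n\ge3$. The first \cite{O1} solves the scalar problem; see also \cite{CO}. The second \cite{O2} recovers a metric and a unitary connection on the trivial bundle of rank two. The Hodge Laplacian falls outside these statements, since it acts on a bundle of rank $\binom nk$ and contains a curvature potential. For $k\le2$ or $k\ge n-2$ one may try to pass to harmonic functions by applying $d$ or $\delta$. We know of no such reduction for the other degrees. Here we treat all degrees at once, as well as surfaces and non-compact manifolds.

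The outline of our argument is that of \cite{O1,O2}. One attaches a common cap and continues a mixed Green kernel in two variables. This kernel transfers solutions from one manifold to the other across small spheres, and the spheres are then shrunk. Harmonic frames, and the conformal Killing equation for the first moment of the transfer, are used in \cite{O2}. We differ at the central step. In place of the uniform angular estimate of those papers we prove a polynomial bound, by an energy identity for an ultrahyperbolic operator built from a negatively curved conformal metric. We make up for the polynomial loss by using moments of high order. No result of \cite{O1,O2} is assumed.

The rest of this section states the results. Section \ref{s:ex} gives an example of non-uniqueness on complete surfaces. Section \ref{s:sep} contains extension lemmas, which are used in Section \ref{s:loc} to prove the continuation theorem. Sections \ref{s:cpt}, \ref{s:2d} and \ref{s:compl} treat compact manifolds, surfaces and complete manifolds.

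\subsection{Notation}
Manifolds, metrics and coefficients are $C^\infty$ up to the boundary. Let $(M,g)$ be connected and oriented, of dimension $n$, with $\p M\neq\emptyset$ and interior $M^\circ$. For a real $k$-form $\omega$ put
\[
\Delta^{(k)}_g\omega=(d\delta+\delta d)\omega,\qquad \D(\omega)=\|d\omega\|_{L^2}^2+\|\delta\omega\|_{L^2}^2 .
\]
The traces $\bt\omega$ and $\bn\omega$ are the pull-backs of $\omega$ and $*\omega$ to $\p M$. Together they determine $\omega$ at boundary points.

An operator on $\R^m$-valued functions in $\Omega\subset\R^n$ is of \emph{Laplace type} if
\[
P=g^{ab}\p_a\p_b+A^a\p_a+V,
\]
where $g$ is a Riemannian metric and $A^a$, $V$ are matrix functions. A \emph{fundamental solution} is a continuous operator $G:C_0^\infty(\Omega)\to C^\infty(\Omega)$ with $PGf=GPf=f$ for $f\in C_0^\infty(\Omega)$. It is a pseudodifferential operator of order $-2$, and we denote its kernel by $G(x,y)$. The formal transpose $P^t$ acts on rows. We write $\Delta=\sum\p_a^2$ and $B_\varrho=\{|x|<\varrho\}$.

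\subsection{The case of a compact manifold}
Let $\Gamma\subset\p M$ be open and non-empty. Given smooth $f=(f_1,f_2)$ with compact support in $\Gamma$, there is a unique $\omega$ with $\Delta_g^{(k)}\omega=0$ and $(\bt\omega,\bn\omega)=f$; see \cite{DS}. As in \cite{JL,KLU}, set
\begin{equation}\label{DN}
\Lambda^{(k)}_{g,\Gamma}f=(\bn d\omega,\bt\delta\omega)|_\Gamma .
\end{equation}
When two manifolds are compared, open subsets of their boundaries are identified by an orientation preserving diffeomorphism, and both are called $\Gamma$.

\begin{thm}\label{t1}
Let $(M_1,g_1)$ and $(M_2,g_2)$ be smooth, compact, connected and oriented, of dimension $n\ge3$. If $\Lambda^{(k)}_{g_1,\Gamma}=\Lambda^{(k)}_{g_2,\Gamma}$ for one $k\in\{0,\dots,n\}$, then there is an isometry $J:M_1\to M_2$ with $J|_\Gamma=\mathrm{id}$.
\end{thm}

\begin{thm}\label{t2}
The same conclusion holds when $n=2$ and $k=1$.
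\end{thm}

The remaining cases, $n=2$ and $k\in\{0,2\}$, fail because the data are conformally invariant \cite[Section 4]{KLU}.

\subsection{The case of a complete non-compact manifold}
Let $M$ be complete as a metric space. Its boundary need not be compact.

\medskip\noindent\textbf{Assumption (A).} There is a compact set $K_0\subset M$ such that, for every compact $K\subset M$,
\[
\|\omega\|^2_{L^2(K)}\le C_K\D(\omega)\quad\text{for all $k$-forms }\omega\in C_0^\infty(M^\circ\setminus K_0).
\]

Under (A), boundary data with compact support have a unique harmonic extension of least energy, and we use this extension in \eqref{DN}. Assumption (A) holds if $0$ is not in the essential spectrum of the Dirichlet realization of $\Delta_g^{(k)}$, as is assumed in \cite{KLU}. It also holds whenever $k\in\{0,n\}$, and whenever the Weitzenb\"ock curvature is non-negative outside a compact set, for instance on manifolds with Euclidean ends. These facts are proved in Section \ref{s:compl}.

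\begin{thm}\label{t3}
Theorems \ref{t1} and \ref{t2} remain true for complete manifolds satisfying \emph{(A)}.
\end{thm}

\subsection{A continuation theorem for systems}
The following result takes the place of analytic continuation. It requires no symmetry of the operators.

\begin{thm}\label{t4}
Let $n\ge3$. Let $P_1,P_2$ be of Laplace type on $\R^m$-valued functions in a connected open set $\Omega\subset\R^n$, with fundamental solutions $G_1,G_2$. Let $B\Subset\Omega$ be an open ball and $p\in\p B$. Suppose that $P_1=P_2$ in $B$ and $G_1=G_2$ in $B\times B$.

Then on some neighborhood $V$ of $p$ there are a diffeomorphism $\kappa$ onto an open set, an invertible matrix function $\Psi$, and a function $c>0$, such that
\[
P_1(\Psi\,\kappa^*w)=c\,\Psi\,\kappa^*(P_2w)\quad\text{for all }w.
\]
In $V\cap B$ one has $\kappa=\mathrm{id}$, $\Psi=I$ and $c=1$.
\end{thm}

\section{An example in dimension two}\label{s:ex}

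For $g=e^{2\varphi}|dz|^2$ and $\omega=\operatorname{Re}(w\,dz)$, direct calculation gives
\begin{equation}\label{2d}
\delta\omega+i*d\omega=-2e^{-2\varphi}\bar\p w,\qquad
\Delta_g^{(1)}\omega=-4\operatorname{Re}\big(\p(e^{-2\varphi}\bar\p w)\,dz\big).
\end{equation}
Take $M=\{|z|\ge1\}$ and $\varphi=a|z|^2$, where $a>0$. These surfaces are complete and real-analytic, with bounded curvature $-4ae^{-2\varphi}$. Their boundaries have length $2\pi e^a$, so no two are isometric. The traces $\bt\omega,\bn\omega$ do not involve $a$.

A trigonometric polynomial on $|z|=1$ extends to a Laurent polynomial $w$. If we cut $w$ off at a large radius, then $\D(\omega)=4\int e^{-2\varphi}|\bar\p w|^2$ becomes arbitrarily small. By density, the infimum of the energy of compactly supported extensions is zero for all boundary data and all $a$.

The Cauchy data of square integrable harmonic forms do not distinguish the surfaces either. For such a form, $w\in L^2$ and $\bar\p w=e^{2\varphi}\bar h$ with $h$ holomorphic. Test this equation against $z^l\chi(|z|-t)$, where $0\le\chi\in C_0^\infty(\R)$. As $t\to\infty$ the left side grows at most polynomially, which forces the $l$-th Laurent coefficient of $h$ to vanish. So $w$ is holomorphic, and the Cauchy data are independent of $a$. Thus (A) cannot be deleted from Theorem \ref{t3}, even for analytic metrics with bounded curvature.

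\section{Extension of separate solutions}\label{s:sep}

In this section $L_1$ and $L_2$ are of Laplace type, with metrics $g_1,g_2$. The first acts in $x$ on the columns of a matrix function $u(x,y)$, and the second acts in $y$ on its rows. Hence they commute. We study
\begin{equation}\label{sys}
L_1u=F,\qquad L_2u=0,
\end{equation}
where $F$ is a given smooth function with $L_2F=0$. On a product whose first factor has a uniquely solvable Dirichlet problem, we can reduce to $F=0$. Indeed, the solution of $L_1u_0=F$ with zero boundary values in $x$ satisfies $L_2u_0=0$ and $|u_0|\le C\sup|F|$.

We use the classical Carleman estimate \cite[Chapter 28]{H}. Let $L$ be of Laplace type and $d\phi\ne0$. Suppose that, in some metric conformal to that of $L$,
\begin{equation}\label{weight}
\Hess\phi(e,e)+\Hess\phi(e',e')>0
\end{equation}
for $e=\nabla\phi/|\nabla\phi|$ and all unit vectors $e'\perp e$. Then, on a relatively compact domain $X$ and for $\lambda\ge\lambda_0$,
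\begin{equation}\label{carl}
\lambda^{3/2}\|e^{\lambda\phi}w\|+\lambda^{1/2}\|e^{\lambda\phi}\nabla w\|\le C\|e^{\lambda\phi}Lw\|,\qquad w\in H_0^2(X).
\end{equation}
The matrix terms of lower order are absorbed by the left side. The constants are stable under small perturbations of $L$. The estimate gives unique continuation and H\"older propagation of smallness. Applied to $L_1+L_2$, it gives unique continuation for \eqref{sys}.

\subsection{Extension from a cross}
Put $X=B_{1/4}$, $Y=\{1/2<|y|<2\}$ and $Y'=\{3/4<|y|<3/2\}$. Let $X^-,Y^-$ be the parts of $X,Y$ where the last coordinate is negative. The next lemma uses the method of doubly orthogonal bases \cite{Z}.

\begin{lem}\label{cross}
There is $a\in(0,1/4)$ with the following property. Let $L_1,L_2$ be close to $\Delta$ in $C^\infty$, and let $u$ be a bounded solution of \eqref{sys}, with $F=0$, in $(X\times Y^-)\cup(X^-\times Y)$. Then there is a solution in $B_a\times Y'$ that agrees with $u$ where both are defined and is bounded by $C\sup|u|$.
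\end{lem}

\begin{proof}
Let $\sup|u|=1$ and fix a ball $B\Subset Y^-$. Restriction to $B$ is injective on the space of $L^2(Y)$ solutions of $L_2b=0$, and maps it boundedly into every $H^s(B)$. So this space has an orthonormal basis $(b_j)$ that is orthogonal in $L^2(B)$, and $\mu_j=\|b_j\|_{L^2(B)}=O(j^{-\infty})$. Propagation of smallness gives $\sup_{Y'}|b_j|\le C\mu_j^\theta$ for some $\theta\in(0,1)$.

The functions $a_j(x)=\mu_j^{-2}(u(x,\cdot),b_j)_{L^2(B)}$ solve $L_1a_j=0$ and are $O(\mu_j^{-1})$ in $X$. In $X^-$ they are the coefficients of $u(x,\cdot)$ in the basis, so there they are $O(1)$.

Apply \eqref{carl} with the weight $|x+e_n/16|^{-1}$. It gives the three spheres inequality for the balls with center $-e_n/16$ and radii $1/16$, $1/16+2a$ and $1/8$. The exponent of the norm on the largest ball tends to zero with $a$. For small $a$ we therefore get $|a_j|\le C\mu_j^{-\theta/2}$ in $B_a$.

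Thus $\sum a_j(x)b_j(y)$ converges uniformly in $B_a\times Y'$. Its sum equals $u$ for $x\in X^-$, and hence for $y\in Y^-$ by unique continuation in $x$.
\end{proof}

\subsection{Extension across a hypersurface}
Call a function $\rho(x,y)$ \emph{admissible} at a point if $d_x\rho\neq0$ and $d_y\rho\ne0$ there, and if, for some $\nu>0$ and some metrics $h_j$ conformal to $g_j$,
\begin{equation}\label{adm}
\Hess\rho(V,V)>\nu\big(2|V^\perp|^2-|V^\parallel|^2\big),\qquad V\ne0 .
\end{equation}
Here we use the metric $h_1\oplus h_2$, and $V=V^\parallel+V^\perp$ with $V^\parallel$ the projection of $V$ onto the span of $(\nabla_x\rho,0)$ and $(0,\nabla_y\rho)$.

Our examples are distance functions. If $h_1=h_2$ has sectional curvature at most $-b<0$ and $\rho$ is its distance function, the second variation formula gives
\begin{equation}\label{index}
\Hess\rho(V,V)\ge\int_0^\rho(|Z'|^2+b|Z|^2).
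\end{equation}
Here $Z$ is the Jacobi field along the minimizing geodesic with end values given by $V^\perp$. Hence $\Hess\rho(V,V)\ge b'|V^\perp|^2$ for some $b'>0$. With $\nu=b'/3$, inequality \eqref{adm} holds with the margin $b'|V|^2/3$. It therefore survives changes of $\rho$ in $C^2$, and of the metrics in $C^1$, that are small compared with this margin.

\begin{lem}\label{levi}
Let $\rho$ be admissible at $z_0$. A solution $u$ of \eqref{sys} in $\{\rho>\rho(z_0)\}$ near $z_0$ extends to a neighborhood of $z_0$. The extension is bounded by $C(\sup_K|u|+\sup|F|)$, where $K$ is a compact subset of $\{\rho>\rho(z_0)\}$. The neighborhood, $K$ and $C$ can be kept fixed under small perturbations of $L_1,L_2$.
\end{lem}

\begin{proof}
We may assume $F=0$, $z_0=0$ and $\rho(0)=0$. Choose $\phi(x)$ and $\psi(y)$, vanishing at $0$, such that $\Phi=\phi+\psi$ has differential $d\rho$ at $0$ and Hessian equal to the right side of \eqref{adm}. Both satisfy \eqref{weight}. On a small product of balls $X\times Y$ we have $\rho\ge\Phi+c|z|^2$.

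Let $\chi_0\in C_0^\infty(X\times Y)$ equal $1$ for $|z|\le a$, and let $0<4\gamma<ca^2$. Let $\chi_1$ be a function of $\Phi$ that equals $1$ for $\Phi\ge-2\gamma$ and $0$ for $\Phi\le-3\gamma$. Then
\[
f_j=\chi_1[L_j,\chi_0]u\in C_0^\infty(X\times Y)
\]
only involves $u$ on a compact subset of $\{\rho>0\}$. The function $e=L_2f_1-L_1f_2$ is supported in $\{\Phi\le-2\gamma\}$.

For $f\in L^2(X)$, let $A_\lambda f\in H_0^2(X)$ be the minimizer of $\|e^{\lambda\phi}(L_1v-f)\|$ over $v$. By \eqref{carl}, $A_\lambda$ is a left inverse of $L_1$ on $H^2_0(X)$, and $A_\lambda$ and $L_1A_\lambda$ are uniformly bounded in the weighted norm. Since $A_\lambda$ commutes with $L_2$, the function $v_\lambda=A_\lambda f_1$ satisfies
\[
L_2v_\lambda=f_2+A_\lambda e,\qquad L_2(L_1v_\lambda-f_1)=(L_1A_\lambda-1)e .
\]
It has compact support in $y$. Thus \eqref{carl} in $y$ yields
\[
\|e^{\lambda\Phi}(v_{\lambda+1}-v_\lambda)\|+\|e^{\lambda\Phi}(L_1v_\lambda-f_1)\|+\|e^{\lambda\Phi}(L_2v_\lambda-f_2)\|\le Ce^{-2\lambda\gamma}.
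\]
As $\lambda\to\infty$ through the integers, $v_\lambda$ converges in $L^2(\{\Phi>-\gamma\})$ to a function $v$ with $L_jv=f_j$. In particular $L_1v=L_2v=0$ near $0$.

To compare $v$ with $u$, let $\gamma'>0$, and let $\chi_2$ be a function of $\Phi$ that equals $0$ for $\Phi\le\gamma'$ and $1$ for $\Phi\ge2\gamma'$. Then \eqref{carl} in $y$ gives $\|e^{\lambda\Phi}(v_\lambda-\chi_2\chi_0u)\|\le C_{\gamma'}e^{2\lambda\gamma'}$. So $v=\chi_0u$ where $\Phi>0$. By unique continuation, $v=u$ in $\{\rho>0\}$ near $0$. The bound and its uniformity follow from the construction and from interior estimates.
\end{proof}

By a \emph{ray} we mean a forward integral curve of $(y-x)\cdot\p_y$.

\begin{lem}\label{sweep}
Let $O\subset\{x\ne y\}$ be open, let $S\subset O$ be relatively closed, and suppose that no ray in $O$ passes from $O\setminus S$ into $S$. Let $\rho\in C^\infty(O)$ have positive derivative along rays. Suppose that $S\cap\{\rho\ge c\}$ is compact and that $\rho$ is admissible at each of its points.

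Then every solution $u$ of \eqref{sys} in $O\setminus S$ extends to $O\setminus(S\cap\{\rho\le c\})$. On each compact subset of this set, $|u|\le C(\sup_K|u|+\sup_{K'}|F|)$ for some compact $K\subset O\setminus S$ and $K'\subset O$. This bound is uniform under sufficiently small perturbations of $L_1,L_2$.
\end{lem}

\begin{proof}
Put $S_t=S\cap\{\rho\le t\}$. Consider those $t\ge c$ for which the assertions hold on $O\setminus S_t$. They include all large $t$, and they include their infimum, by taking a union. It suffices to show that such a $t>c$ can be decreased.

Apply Lemma \ref{levi} at each point of the compact set $S\cap\{\rho=t\}$. Shrink each of the resulting neighborhoods so that a ray starting in the smaller one enters $\{\rho>t\}$ before leaving the larger one. A ray starting outside $S_t$ stays outside $S_t$. Unique continuation along rays now shows that the local extensions agree with $u$ off $S_t$, and with one another. Finitely many of the smaller neighborhoods cover $S_t\setminus S_{t'}$ for some $t'<t$.
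\end{proof}

\section{Continuation of systems. Proof of Theorem \ref{t4}}\label{s:loc}

\subsection{Normalization}
The following duality argument goes back to Malgrange; see also \cite{LLS,O1,O2}. It applies equally to bundles over a connected manifold.

\begin{lem}\label{jets}
Let $P$ be of Laplace type in a connected set $\Omega$, with fundamental solution $G$. Let $U_0\subset\Omega$ be open and non-empty, and let $f$ range over $C_0^\infty(U_0)$.

\emph{(a)} A linear functional on $2$-jets at $x$ that annihilates all $Gf$ has the form $w\mapsto c\cdot Pw(x)$.

\emph{(b)} If $x\ne x'$, then $f\mapsto(Gf(x),Gf(x'))$ is onto.
\end{lem}

\begin{proof}
Let $\ell$ be a distribution supported at one or two points that annihilates all $Gf$. Then $w=G^t\ell$ vanishes in $U_0$ and $P^tw=\ell$. By unique continuation, $w$ is supported at the same points. Since $P^t$ raises the order of such a distribution by exactly two, both claims follow.
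\end{proof}

Take $U_0\Subset B$. The functions $G_1f$ and $G_2f$ agree in $B$, and so they agree to infinite order at $p$. By (a), their $1$-jets at $p$ are arbitrary. We use $m$ of these pairs as frames near $p$. We use the first components, in these frames, of $n$ further pairs as coordinates. The changes made for $j=1$ and $j=2$ coincide in $B$.

After a linear change of coordinates, and multiplication of $P_j$ by a positive function, we have $p=0$ and
\begin{equation}\label{norm}
P_j=g_j^{ab}\p_a\p_b+A_j^a\p_a,\qquad g_j^{nn}=1,\qquad g_j^{ab}(0)=\delta^{ab}.
\end{equation}
The operators agree in an open set $W$ with smooth boundary near $0\in\p W$ and outer normal $e_n$ there. The kernels agree in $W\times W$. There are also solutions $v_j^a$ of $P_jv_j^a=0$, with first component $x^a$, that vanish at $0$ and satisfy $v_1^a=v_2^a$ in $W$. It remains to prove that
\[
Q=P_1-P_2
\]
vanishes near $p$.

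Substitute $\e(x-\frac65e_n)$ for $x$, and multiply $P_j$, $G_j$, $v_j^a$ by $\e^2$, $\e^{n-2}$, $\e^{-1}$. Add constants to the $v_j^a$ so that their first components are again $x^a$. We keep the same notation. Now $p\in B_{3/2}$, and as $\e\to0$ the following hold.
\begin{itemize}
\item $P_j\to\Delta$ in $C^\infty_{\rm loc}$, and the $v_j^a$ stay bounded in $C^\infty_{\rm loc}$.
\item $W$ contains any given compact subset of $\{x_n<6/5\}$, in particular $\overline{B_1}$.
\item $G_1-G_2\to0$ locally uniformly off the diagonal, because both kernels tend to the Newtonian kernel.
\end{itemize}
On bounded sets we also have the usual kernel estimates, uniformly in $\e$:
\begin{equation}\label{ker}
|\p_{x,y}^\alpha G_2(x,y)|\le C_\alpha|x-y|^{2-n-|\alpha|},\qquad|\alpha|\ge1 .
\end{equation}
We shall construct solutions of
\begin{equation}\label{mixed}
P_1u=F:=-QG_2,\qquad P_2^tu=0,
\end{equation}
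where $P_1$ and $Q$ act in $x$, and $P_2^t$ acts in $y$. The mixed Green kernel is $G_2+u$. By \eqref{ker}, $F\to0$ in $C^\infty$ off the diagonal.

\subsection{Extension at a fixed distance from the diagonal}

\begin{prop}\label{init}
Fix $\tau>0$. For small $\e$, the system \eqref{mixed} has a solution in $\{|x|<3,\ |y|<4,\ |x-y|>\tau\}$ that vanishes for $|x|<1$. It tends to zero uniformly, with all derivatives, as $\e\to0$.
\end{prop}

\begin{proof}
Off the diagonal, put $u=0$ for $x\in W$ and $u=G_1-G_2$ for $y\in W$. These definitions are consistent, they solve \eqref{mixed}, and they tend to zero locally uniformly. For this proof translate the coordinates by $5e_n$. Then $\overline{B_4}$ becomes a compact subset of the hyperbolic space $H=\{x_n>0\}$, whose distance we call $d_H$.

If $d_0$ is large and $d_H(x^0,y^0)\ge d_0$, then $\min(x_n^0,y_n^0)\le at/4$. Here $t=|x^0-y^0|$ and $a$ is the constant of Lemma \ref{cross}. Suppose that $x^0_n$ is the smaller height; otherwise exchange the variables. Reduce to $F=0$, and apply that lemma at scale $t$, centered at the projection of $x^0$ to $\p H$. For small $\e$ we get a solution near $(x^0,y^0)$ that tends to zero with $\e$.

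This solution continues the function defined above along the path $(x-se_n,y-se_n)$, $0\le s\le at/2$, which stays in the product given by the lemma. Continuation along a path is unique, so these local solutions agree on overlaps. They vanish when $x$ lies in the translate of $B_1$.

Let $b(x)=\log\cosh d_H(x,e_n)$. This function is proper on $H$, with bounded hyperbolic gradient and Hessian. Fix $c>0$. By \eqref{index} and the homogeneity of $H$, for small $\eta>0$ the function
\[
\rho=d_H(x,y)-\eta b(x)
\]
is admissible for the Euclidean operators wherever $c\le d_H\le d_0$. It increases along rays. Put
\[
O=\{b(x)<d_0/\eta,\ 0<d_H<d_0+1\},\qquad S=O\cap\{d_H\le d_0\}.
\]
The set $S\cap\{\rho\ge c\}$ is compact. For small $\e$, we have already defined $u$ on the relatively compact set $O\setminus S$. Lemma \ref{sweep} extends it to $O\cap\{\rho>c\}$, and shows that it tends to zero locally uniformly there.

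If $d_0$ is large and $c,\eta$ are small, this set contains the closure of the set in the statement. The convergence of derivatives follows from interior estimates. The vanishing for $x$ in the translate of $B_1$ follows from unique continuation in $y$.
\end{proof}

\subsection{The transfer operator}
Assume $\tau<1/4$. Let $\mathcal V$ be the space of bounded solutions of $P_2v=0$ in $B_{7/2}$, with the supremum norm. Take $\chi\in C_0^\infty(B_{7/2})$ equal to $1$ near $\overline{B_{13/4}}$, and define
\begin{equation}\label{T}
Tv(x)=v(x)+\int u(x,y)P_2(\chi v)(y)\,dy,\qquad x\in B_3 .
\end{equation}
Since $\int G_2(x,y)P_2(\chi v)(y)\,dy=v(x)$, we have $P_1Tv=Qv-Qv=0$. Thus $Tv$ is the unique solution of $P_1Tv=0$ in $B_3$ that equals $v$ in $B_1$. In particular, $T$ fixes constants and $Tv_2^a=v_1^a$. Also $|Tv-v|\le o(1)\|v\|$ as $\e\to0$. Hence every derivative of $Tv$ is $O(\|v\|)$ in $B_2$, with constants independent of $\tau$ once $\e$ is small.

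Call an operator $\sum e_\alpha\p^\alpha$ \emph{reduced} if only terms with $\alpha_n\le1$ occur. By \eqref{norm}, $Q$ is reduced. Every differential operator equals a reduced one of no greater order, modulo operators of the form $A\circ P_2$. Likewise, the $l$-jet of a solution is determined by its derivatives with $|\alpha|\le l$ and $\alpha_n\le1$.

Let $\mathcal B_l\subset\mathcal V$ consist of the solutions whose values on $\p B_4$ are those of a fixed basis of the $\R^m$-valued harmonic polynomials of degree at most $l$. We include a basis of the constants. As $\e\to0$ these solutions converge to the polynomials. So at each point of $B_2$ their $l$-jets form a basis of the $l$-jets of solutions, with uniform bounds. Consequently, a reduced operator of order at most $l$ can be prescribed freely on $\mathcal B_l$, and its coefficients are controlled in each $C^i$ by its values there.

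Write $|Q|_1(x)$ for the maximum of the coefficients of $Q$ and their first derivatives at $x$, in absolute value. The next lemma says that a transfer which is nearly a differential operator is nearly the identity. The link between such operators and conformal Killing tensors is familiar from \cite{E}.

\begin{lem}\label{alg}
Fix an integer $L\ge2$ and $0<\theta\le1/4$, and let $\e$ be small. Let $1\le\varrho\le2$ and $\beta>0$. Suppose that $|Tv(x)|\le\beta\|v\|$ whenever $|x|\le\varrho$ and $v\in\mathcal V$ has zero $L$-jet at $x$. Then, for $|x|\le\varrho$ and all $v\in\mathcal V$,
\[
|Tv(x)-v(x)|\le C\beta^{1-\theta}\|v\|,\qquad |Q|_1(x)\le C\beta^{1-\theta},
\]
with $C$ independent of $\e,\tau,\varrho,\beta$.
\end{lem}

\begin{proof}
We may assume $\beta\le1$. Let $E$ be the reduced operator of order at most $L$ with $Ev=Tv-v$ for $v\in\mathcal B_L$. It vanishes in $B_1$ and has no term of order zero. Subtracting a combination of $\mathcal B_L$ with the same $L$-jet at a given point, we find
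\begin{equation}\label{rem}
|Tv-v-Ev|\le C\beta\|v\|\quad\text{in }B_\varrho,\qquad v\in\mathcal V .
\end{equation}
Let $\mathfrak m$ be the supremum of the coefficients of $E$ in $B_\varrho$. It tends to zero with $\e$.

Call a function \emph{negligible} if, for all $i$ and all $\theta'>0$, its $C^i(B_\varrho)$ norm is at most $C_{i,\theta'}(\beta+\mathfrak m^2)^{1-\theta'}$. All functions below are uniformly bounded in each $C^i$. By interpolation it therefore suffices to check $i=0$.

For $v\in\mathcal B_L$ we have $Qv=-P_1Ev$. So the coefficients of $Q$ are $O(\mathfrak m^{1-\theta'})$ in each $C^i$, and those of $QE$ are negligible. For $v\in\mathcal B_{L+2}$, the function
\[
(Q+[P_2,E]+QE)v=P_1(v+Ev-Tv)
\]
is negligible by \eqref{rem}. Hence \emph{the reduced form of $Q+[P_2,E]$ has negligible coefficients}.

Let $E_l$ be the part of $E$ of order $l$, and let $\sigma_l(x,\xi)$ be obtained from it by replacing $\p$ with $\xi$. Put $\mathsf p=g_2^{ab}\xi_a\xi_b$. The commutator $[P_2,E_l]$ has order at most $l+1$, and its part of that order is
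\[
\mathcal K\sigma_l=\p_\xi\mathsf p\cdot\p_x\sigma_l-\p_x\mathsf p\cdot\p_\xi\sigma_l+[A_2^a\xi_a,\sigma_l].
\]
We claim that for some $i=i(l,n)$, and all reduced symbols $\sigma$ of degree $l$ that vanish in $B_1$,
\begin{equation}\label{ft}
\sup_{B_\varrho}|\sigma|\le C\|\mathcal K\sigma\bmod\mathsf p\|_{C^{i}(B_\varrho)} .
\end{equation}

Indeed, as $\e\to0$, the operator $\sigma\mapsto\mathcal K\sigma\bmod\mathsf p$ tends to one with constant coefficients. Its symbol at $\eta\in\C^n$ multiplies each matrix entry by $2\eta\cdot\xi$ in the ring $\C[\xi]/(\xi\cdot\xi)$. This ring is an integral domain because $n\ge3$. So the symbol is injective for every complex $\eta\ne0$.

By the Nullstellensatz there is $i$ such that, for the limit operator, each derivative of $\sigma$ of order $i+1$ is a combination of derivatives of $\mathcal K\sigma\bmod\mathsf p$ of order $i$. This expresses the surjectivity of a finite matrix. It thus persists for small $\e$, with bounded coefficients and with additional terms involving the $i$-jet of $\sigma$. That jet therefore solves a linear ordinary differential equation along each radius, with zero initial value. This proves \eqref{ft}.

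Now let $l$ descend from $L$ to $2$. If $E_{l'}$ is negligible for all $l'>l$, the terms of order $l+1$ in $Q+[P_2,E]$ show that $\mathcal K\sigma_l\bmod\mathsf p$ is negligible. By \eqref{ft}, so is $\sigma_l$.

For $l=1$ there is also the principal part of $Q$, which is a multiple of the identity matrix. The operator $\mathcal K$ preserves both scalar and trace-free matrices, so the same argument applies to the trace-free part of $\sigma_1$. Thus $E=X^a\p_a$ modulo negligible terms, with scalar $X^a$. The first component of $Tv_2^a-v_2^a$ is zero, so \eqref{rem} shows that $X^a$ is negligible too.

We have proved $\mathfrak m\le C(\beta+\mathfrak m^2)^{1-\theta/2}$. Since $\mathfrak m$ is small, it follows that $\mathfrak m\le C\beta^{1-\theta/2}$. Both assertions follow from this, \eqref{rem}, and the bound for $Q$ above.
\end{proof}

\subsection{A negatively curved metric}
For $1/2\le|x|\le3$, $0<t\le1$ and a small constant $\mu>0$, put
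\[
s=\frac23-\frac1{|x|},\qquad q_t=t\log(1+e^{s/t}),\qquad R_t=\mu q_t^6,\qquad r_t=R_t^3 .
\]
The function $q_t$ increases with $s$ and with $t$, and $\log q_t$ is concave in $s$. Elementary calculation also gives
\[
s<q_t<1,\qquad \p_s\log q_t\ge\tfrac12,\qquad |\p_x^\alpha\log q_t|\le C_\alpha q_t^{-|\alpha|}\ \ (|\alpha|\ge1),\qquad q_t^2\le3q_{t/2}.
\]
Hence, for $\mu\le3^{-6}$,
\begin{equation}\label{R}
R_t^2\le R_{t/2}\le R_t,\qquad R_t\ge\mu6^{-6}\ \text{ for }|x|\ge2,\qquad \lim_{t\to0}R_t=0\ \text{ for }|x|\le\tfrac32 .
\end{equation}
We fix $t$ and drop it from the notation. The constants $c,C$ are independent of $t,\mu,\tau,\e$. The letter $\vartheta$ denotes quantities that tend to zero as $\mu,\e\to0$, uniformly in $t$.

Let $\hat g_j=r^{-2}g_j$ and $\sigma=-\log r$. Then $\sigma_s\le-9$ and $\sigma_{ss}\ge0$. For a $2$-plane $\pi$, with norms and Hessians taken in $g_2$,
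\begin{align*}
-r^{-2}\sec_{\hat g_2}(\pi)&=\sigma_{ss}|ds_\pi|^2+\sigma_s^2|ds_{\pi^\perp}|^2+\sigma_s\tr_\pi\Hess s-\sec_{g_2}(\pi)\\
&\ge|\sigma_s|\big(9|ds_{\pi^\perp}|^2-\tr_\pi\Hess s\big)-\sec_{g_2}(\pi).
\end{align*}
In the Euclidean metric, let $\gamma$ be the squared length of the projection of $x/|x|$ to $\pi$. The bracket then equals $9(1-\gamma)|x|^{-4}+(3\gamma-2)|x|^{-3}$, which is at least $|x|^{-3}$. So, for small $\e$,
\begin{equation}\label{curv}
-Cr^2q^{-2}\le\sec_{\hat g_2}\le-cr^2 .
\end{equation}

Let $\rho$ be the distance function of $\hat g_2$, considered on
\[
O=\{3/4<|x|<5/2,\ 0<|x-y|<5R(x)\}.
\]
After a dilation by $q(x)$, the metric $r(x)^2\hat g_2$ has uniformly bounded derivatives on a ball of fixed radius about $x$, while $R/q\le\mu$. It follows that $\rho$ is smooth on $O$ and has positive derivative along rays. Moreover, $q$, $R$ and $r$ vary by a factor $1+\vartheta$ along the minimizing geodesic, and
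\begin{equation}\label{small}
\rho=(1+\vartheta)|x-y|/r,\qquad \rho r/q^2\le C\mu .
\end{equation}
From now on $q,R,r$ are evaluated at $x$ unless indicated otherwise. Derivatives and norms refer to $\hat g_2\oplus\hat g_2$, and tangent spaces at $x$ and $y$ are identified by parallel transport. By \eqref{index}, \eqref{curv} and Hessian comparison, for $V=(V_1,V_2)$ and $\rho\ge1/2$,
\begin{gather}
c\big(\rho^{-1}|V_1^\perp-V_2^\perp|^2+r^2\rho|V^\perp|^2\big)\le\Hess\rho(V,V)\le C|V|^2,\label{hess}\\
\Delta_x\rho,\ \Delta_y\rho=(n-1)/\rho+O(\rho r^2q^{-2}).\label{lap}
\end{gather}
Put $N=7n$. If
\begin{equation}\label{Q}
|Q|_1\le R^N\quad\text{for }3/4<|x|<5/2,
\end{equation}
then $\hat g_1-\hat g_2$ and its covariant derivative are $O(r^3)$. This is small compared with the margin in \eqref{hess}. Hence $\rho$ is admissible for $P_1,P_2^t$ on $O\cap\{\rho\ge1/2\}$.

\subsection{The energy estimate}
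The point of the next estimate is that it requires no information on the inner boundary $\rho=1$.

\begin{prop}\label{energy}
Assume \eqref{Q}, and let $\mu,\e$ be small. If $w$ is smooth and compactly supported on $O\cap\{\rho\ge1\}$, not necessarily vanishing at $\rho=1$, then
\[
\int_{\rho\ge2}|w|^2\,dx\,dy\le C\int_{\rho\ge1}r^{-2n-1}\big(|P_1w|^2+|P_2^tw|^2\big)\,dx\,dy .
\]
\end{prop}

\begin{proof}
Put $v=(r(x)r(y))^{(n-2)/2}w$. Conjugate $P_1$ and $P_2^t$ by the same factor, and multiply them by $r(x)^2$ and $r(y)^2$ respectively. By the conformal transformation law for the Laplacian, the resulting operators in $x$ and in $y$ are
\begin{equation}\label{hatP}
\hat P_j=\Delta_{\hat g_j}+a_j\cdot\nabla+b_j,\qquad |a_j|\le\vartheta r,\qquad|b_j|\le Cr^2q^{-2},
\end{equation}
where $\Delta_{\hat g_j}=\dv\operatorname{grad}$. Put $f=(\rho-1)^{2n}$ and $Z=\nabla_xv+\nabla_yv$. Integrating over $\{\rho\ge1\}$ with the Riemannian volume, define
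\[
I=\int f\big(\rho^{-1}|Z|^2+r^2\rho|dv|^2+r^2\rho^{-1}|v|^2\big),\qquad
I_0=\int f\rho\big(|\hat P_1v|^2+|\hat P_2v|^2\big).
\]
The volume form is comparable to $r^{-2n}dx\,dy$, and $f\rho\le Cr^{-2n-1}$. So it suffices to prove $I\le CI_0$.

Consider the tensors of signature $(n,n)$
\[
\A=|d_x\rho|_{\hat g_1}^{-2}\,\hat g_1^{-1}\oplus(-\hat g_2^{-1}),\qquad \A_0=\hat g_2^{-1}\oplus(-\hat g_2^{-1}).
\]
Then $\A(d\rho,d\rho)=0$, the tensor $\A_0$ is parallel, and $\A-\A_0$ and $\nabla\A$ are $O(r^3)$. Set
\[
X=\A\,d\rho,\qquad Y=\langle Xv,\A\,dv\rangle-\tfrac12\A(dv,dv)X .
\]
Since $X\rho=0$, we have $Y\rho=|Xv|^2$. Differentiation gives
\begin{multline*}
\dv Y=\langle Xv,\dv\A\,dv\rangle+\Hess\rho(\A_0dv,\A_0dv)\\
-\tfrac12(\Delta_x\rho-\Delta_y\rho)\A_0(dv,dv)+O(r^3)|dv|^2 .
\end{multline*}
As $f$ vanishes at $\rho=1$, we have $\int(f'|Xv|^2+f\dv Y)=0$.

Here $f'\ge f/\rho$, and $Xv$ equals the component of $Z$ along the geodesic, up to sign and an error $O(r^3)|dv|$. Also $\A_0dv=(\nabla_xv,-\nabla_yv)$. By \eqref{hess}, the term $f'|Xv|^2$ and the Hessian term together control $f(\rho^{-1}|Z|^2+r^2\rho|\nabla_y^\perp v|^2)$, up to an error $O(r^3)f|dv|^2$. For the other terms, \eqref{lap} and \eqref{hatP} give
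\begin{align*}
|(\Delta_x\rho-\Delta_y\rho)\A_0(dv,dv)|&\le C\rho r^2q^{-2}|Z||dv|,\\
|\dv\A\,dv|&\le C\big(|\hat P_1v|+|\hat P_2v|+r^2q^{-2}|v|\big)+\vartheta r|dv| .
\end{align*}
Using \eqref{small} and the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{tang}
\int f\big(\rho^{-1}|Z|^2+r^2\rho|\nabla_y^\perp v|^2\big)\le C\sqrt{II_0}+\vartheta I .
\end{equation}

It remains to control $v$ and its radial derivative $v_\rho$ in $y$. Fix $x$ and put $h=\rho(\rho-1)f$. Then $h'$ is comparable to $\rho f$, and $h'\ge2nh/\rho$. The divergence in $y$ of $h(\langle v_\rho,\nabla_yv\rangle-\frac12|\nabla_yv|^2\nabla_y\rho)$ is
\[
h\langle v_\rho,\Delta_yv\rangle+\tfrac12h'\big(|v_\rho|^2-|\nabla_y^\perp v|^2\big)+h\big(\Hess_y\rho(\nabla_yv,\nabla_yv)-\tfrac12\Delta_y\rho\,|\nabla_yv|^2\big).
\]
Since $\Hess_y\rho\ge0$ and $0\le\Delta_y\rho\le n/\rho$, integration in $y$ gives
\[
\int f\rho|v_\rho|^2\le C\int f\big(\rho|\nabla_y^\perp v|^2+\rho^3|\Delta_yv|^2\big).
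\]
Integrating the divergence of $f|v|^2\nabla_y\rho$ gives $\int f\rho^{-1}|v|^2\le4\int f\rho|v_\rho|^2$.

Multiply these two inequalities by $r(x)^2$ and integrate in $x$. By \eqref{small} and \eqref{hatP}, $\int fr^2\rho^3|\Delta_yv|^2\le CI_0+\vartheta I$. Finally, $|dv|\le|Z|+2|\nabla_yv|$ and $r\rho\le1$. Together with \eqref{tang} this yields $I\le C\sqrt{II_0}+CI_0+\vartheta I$, and so $I\le CI_0$.
\end{proof}

\subsection{Shrinking the tube}
Put $L=2N+2n+5$ and $\theta=1/L$. We choose $\mu$ first, then $\tau$, then $\e$. Let $D_t$ be the set of $(x,y)\in B_3\times B_4$, $x\ne y$, for which either $|x|<1$, or $|x|\ge1$ and $|x-y|>\min(\tau,R_t(x))$. Consider the following statement.

\medskip\noindent
$(H_t)$: The solution $u$ extends to $D_t$ and vanishes for $|x|<1$. For $1\le|x|<3$ one has $|Q|_1(x)\le R_t(x)^N$, and $|u(x,y)|\le R_t(x)^N$ whenever $|x-y|>R_t(x)$.

\medskip
Choose $\tau$ so that $\tau\le R_1$ for $|x|\ge1$, and $\tau\le r_t/4$ for $|x|\ge2$ and all $t$. By Proposition \ref{init} and \eqref{R}, for small $\e$ the statement $(H_1)$ holds. Moreover, in the region $|x|\ge2$, $|x-y|>\tau$, the quantities $|u|$, $|\nabla u|$ and $|Q|_1$ are at most $R_t^N$ for all $t$. We now assume $(H_t)$ and prove $(H_{t/2})$. Only the region $1\le|x|\le2$ needs attention. Gradients are again Euclidean.

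\emph{Extension.} Let $S=O\setminus D_t$. By the choice of $\tau$, the set $S\cap\{\rho\ge1/2\}$ lies in $1\le|x|\le2$ and is compact. Since \eqref{Q} holds, Lemma \ref{sweep} extends $u$ to $O\cap\{\rho>1/2\}$. For small $\mu$ we have $R_{t/2}\ge R^2\ge12r$, so $u$ is now defined in $D_{t/2}$.

\emph{A polynomial bound.} Let $\chi=\chi_1(x)\chi_2(|x-y|/R)$. Here $\chi_1=1$ for $|x|\le9/4$ and $\chi_1=0$ for $|x|\ge7/3$, while $\chi_2=1$ on $[0,2]$ and $\chi_2=0$ on $[3,\infty)$. Since $u=0$ for $|x|<1$, Proposition \ref{energy} applies to $w=\chi u$.

On $O\cap\{\rho\ge1\}$ we have $|F|\le CR^Nr^{-n}$ by \eqref{ker}. Derivatives of $\chi$ occur only where $2R\le|x-y|\le3R$ or $|x|\ge9/4$. In the first region $(H_t)$ and interior estimates apply, and in the second Proposition \ref{init} applies. Therefore
\[
|P_1w|+|P_2^tw|\le CR^Nr^{-n}=Cr^{4n/3}.
\]
As $8n/3\ge2n+1$, we get $\int_{\rho\ge2}|\chi u|^2\,dx\,dy\le C$. Interior estimates for $P_1+P_2^t$, on balls of radius $r/10$ in $\R^{2n}$, now give
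\begin{equation}\label{poly}
|u(x,y)|\le Cr^{-n},\qquad 1\le|x|\le2,\quad4r\le|x-y|\le5r .
\end{equation}

\emph{Improvement.} Since $P_2^tu=0$, at such a point $x$ we may replace the cutoff in \eqref{T} by one supported in $B(x,5r)$ and equal to $1$ on $B(x,4r)$. This defines $Tv(x)$ for every solution $v$ in $B(x,6r)$. By \eqref{poly},
\[
|Tv(x)-v(x)|\le Cr^{-2}\sup_{B(x,6r)}|v| .
\]
If $v$ has zero $L$-jet at $x$, the right side is at most $Cr^{L-1}\|v\|_{C^{L+1}(B(x,6r))}$.

Now $r$ increases with $|x|$. So, for any $x$ with $1\le|x|\le2$, Lemma \ref{alg} applies with $\varrho=|x|$ and $\beta=Cr(x)^{L-1}$. It gives $|Q|_1(x)\le Cr^{L-2}$. It also gives
\begin{equation}\label{gain}
|Tv(x)-v(x)|\le Cr^{L-2}\|\nabla v\|_{C^L(B(x,6r))}
\end{equation}
for all solutions $v$ in $B(x,6r)$. To see this, subtract from $v$ the constant $v(x)$ and then a combination of $\mathcal B_L$ with the same $L$-jet at $x$.

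We apply \eqref{gain} by means of the identity
\[
u(x,y)=\big((T-1)G_2(\cdot,y)\big)(x),\qquad |y|<4,\quad|x-y|>7r .
\]
It holds for $7/2<|y|<4$, because then $TG_2(\cdot,y)$ and $G_2(\cdot,y)+u(\cdot,y)$ are annihilated by $P_1$ in $B_3$ and agree in $B_1$. It holds for the remaining $y$ by unique continuation for $P_2^t$. For $|x-y|>R_{t/2}\ge R^2$, it follows from \eqref{ker} and \eqref{gain} that
\[
|u(x,y)|\le CR^{3(L-2)}R^{2(1-n-L)}=CR^{2N+1}.
\]
The constant is independent of $\mu$, and $R\le\mu$. So for small $\mu$ both $|u|$ and $|Q|_1$ are at most $R^{2N}\le R_{t/2}^N$. This proves $(H_{t/2})$.

Thus $(H_t)$ holds for $t=2^{-i}$ and all $i$, with $\e$ fixed. By \eqref{R}, $Q=0$ in $B_{3/2}$, which is a neighborhood of $p$. Undoing the normalizations proves Theorem \ref{t4}. \qed

\section{The case of a compact manifold. Proof of Theorem \ref{t1}}\label{s:cpt}

\subsection{Reconstruction near the boundary}
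We use the following result \cite[Corollary 2.1]{JL}. For $n\ge3$ and $0\le k\le n$, the map \eqref{DN} is a classical pseudodifferential operator, and its full symbol determines the Taylor series of the metric at the boundary, in boundary normal coordinates. The determination is local, so these series agree on $\Gamma$ for $g_1$ and $g_2$.

Let $0\le b\in C_0^\infty(\Gamma)$ be small and not identically zero. Attach to each $M_j$ the cap $U=\{-b(x')<x_n<0\}$, with one and the same smooth extension of the metrics. We obtain smooth manifolds with boundary $\widetilde M_j$. Denote their interiors by $N_j$.

\subsection{Green's forms}
Let $G_j$ be the inverse of $\Delta_{g_j}^{(k)}$ on $\widetilde M_j$ with $\bt\omega=\bn\omega=0$. It is symmetric. For $f\in C_0^\infty(U)$,
\[
(G_jf,f)=\sup_\omega\big(2(f,\omega)-\D(\omega)\big),
\]
where $\omega$ runs over continuous, piecewise smooth, compactly supported forms that vanish on $\p\widetilde M_j$. The trace of such a form on $\p M_j$ has compact support in $\Gamma$.

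Minimize first over the part of $\omega$ in $M_j$, keeping this trace fixed. The infimum of the energy in $M_j$ is that of the harmonic extension $\omega'$. By Stokes' formula it equals
\[
\int_\Gamma(\bt\omega'\wedge\bn d\omega'-\bt\delta\omega'\wedge\bn\omega'),
\]
which is determined by $\Lambda_{g_j,\Gamma}^{(k)}$. So $(G_1f,f)=(G_2f,f)$. By polarization, $G_1=G_2$ in $U\times U$.

\subsection{Construction of the isometry}
Fix a ball $U_0\Subset U$, and put $\omega_j^f=G_jf$ for $f\in C_0^\infty(U_0)$. Call $x\in N_1$ \emph{matched} if there is an isometry $J$ from a neighborhood of $x$ into $N_2$ such that $J^*\omega_2^f=\omega_1^f$ for all $f$. By Lemma \ref{jets}(b), applied on $N_2$ and on $N_1$, these maps fit together to an injective local isometry $J$ of the open set of matched points. This set contains $U$, and $J=\mathrm{id}$ there. Let $W$ be its component containing $U_0$.

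For $h\in C_0^\infty(W)$, the form $G_1h-J^*G_2J_*h$ is harmonic in $W$. By the symmetry of $G_j$ it vanishes in $U_0$, and hence it vanishes in $W$. So $J$ identifies the two Green's operators on $W\times W$.

Suppose that $W\ne N_1$. Then there is a small convex geodesic ball $B_*\subset W$ with a boundary point $p\notin W$. Since $J$ is Lipschitz on $B_*$, it has a limit $p'\in\widetilde M_2$ at $p$. We have $|\omega_2^f(p')|=|\omega_1^f(p)|\ne0$ for some $f$, so $p'\in N_2$. Neither $p$ nor $p'$ lies in $\overline{U_0}$, by the injectivity of $J$.

Choose $x_0\in B_*$ close to $p$. Then $\exp_{J(x_0)}\circ\,dJ(x_0)\circ\exp_{x_0}^{-1}$ is a diffeomorphism near $p$ that agrees with $J$ in $B_*$. Use it to pull back $g_2$ and $G_2$. Theorem \ref{t4} then applies in a chart at $p$, with a coordinate ball $B\subset B_*$ tangent at $p$.

We obtain a diffeomorphism $J'$ from a connected neighborhood $V$ of $p$ into $N_2$, a bundle automorphism $\Psi$, and a function $c>0$. With $g'=J'^*g_2$, they satisfy
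\[
\Delta_{g_1}^{(k)}\Psi=c\,\Psi\Delta_{g'}^{(k)},\qquad g_1^{-1}=c\,g'^{-1}.
\]
In $V\cap B$ we have $J'=J$, $\Psi=I$ and $c=1$. We may assume that $V$ and $J'(V)$ avoid $\overline{U_0}$. We claim that $c=1$ in $V$.

Let $1\le k\le n-1$. The operator $d\delta$ preserves harmonic forms. So $d\delta_{g_1}\Psi-\Psi d\delta_{g'}$ sends each $J'^*\omega_2^f$ to a $g_1$-harmonic form that vanishes in $V\cap B$, and therefore in $V$. By Lemma \ref{jets}(a), its principal symbol is divisible by $g'(\xi,\xi)$. Thus, for every complex null covector $\xi\neq0$,
\[
\Psi\,\mathcal N(\xi)\Psi^{-1}=c\,\mathcal N(\xi),\qquad\text{where }\mathcal N(\xi)=\xi\wedge\iota_{\xi^\sharp}
\]
is computed with $g'$. Now $\mathcal N(\bar\xi)=\mathcal N(\xi)^*$, and $\mathcal N(\xi)\ne0$ for this range of $k$. Hence $\mathcal N(\xi)\mathcal N(\bar\xi)$ has positive trace. It is similar to $c^2$ times itself, so $c=1$.

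The Hodge star reduces the case $k=n$ to $k=0$. When $k=0$, the function $\Psi$ is $g_1$-harmonic and equals $1$ in $V\cap B$, so $\Psi=1$. Comparing the first order terms then gives $(n-2)\,dc=0$, and again $c=1$.

So $J'$ is an isometry. The forms $\omega_1^f$ and $J'^*\omega_2^f$ are harmonic in $V$ and agree in $V\cap B$. They therefore agree in $V$, and $p\in W$. This contradiction proves that $W=N_1$.

Exchanging the manifolds gives a local isometry $N_2\to N_1$, which is the inverse of $J$ by Lemma \ref{jets}(b). Since $J=\mathrm{id}$ on $U$, it restricts to an isometry $M_1^\circ\to M_2^\circ$. This extends to the metric completions. The extension is smooth up to the boundary because it preserves the normal geodesics, and it is the identity on $\{b>0\}$.

Finally, two isometries that agree on an open part of the boundary coincide. We can choose $b$ to be positive both on a fixed patch and at any given point of $\Gamma$. Hence $J|_\Gamma=\mathrm{id}$. \qed

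\section{The case of a compact surface. Proof of Theorem \ref{t2}}\label{s:2d}

For a smooth surface and $k=1$, the full symbol of \eqref{DN} determines the Taylor series of the metric at the boundary \cite[Proposition 4.2]{KLU}. We can therefore follow Section \ref{s:cpt} up to the use of Theorem \ref{t4}. At that stage we have two metrics near $p$ that agree in $B$, and we must extend $J$ to an isometry near $p$.

By \eqref{2d}, the function $\delta\omega_j^f-i*d\omega_j^f$ is holomorphic near $p$ for the $j$-th metric. The two functions agree in $B$. By Lemma \ref{jets}(a), we can choose $f$ so that their differentials at $p$ are non-zero. Using them as coordinates $z$, we write the metrics as $e^{2\varphi_j}|dz|^2$. The equations for $\omega=\operatorname{Re}(w\,dz)$ become
\[
P_jw=4e^{2\varphi_j}\p(e^{-2\varphi_j}\bar\p w)=\Delta w-8\,\p\varphi_j\,\bar\p w=0 .
\]
These real systems have the form \eqref{norm}. If $P_1=P_2$ near $p$, then the real function $\varphi_1-\varphi_2$ is constant there, hence zero, and we have the required isometry. We subtract a common constant from $\varphi_1,\varphi_2$, so that they tend to zero under the dilation.

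After the normalization, Section \ref{s:loc} uses the assumption $n\ge3$, or the solutions $v_j^a$, in only two places. The first is the convergence $G_1-G_2\to0$. Here each kernel is $(2\pi)^{-1}\log|x-y|\,I$ plus a continuous function. So their difference is continuous and vanishes at $(p,p)$, and it tends to zero under the dilation. The second is Lemma \ref{alg}.

\begin{proof}[Proof of Lemma \ref{alg} for these operators]
By unique continuation from $B_1$, the operator $T$ is complex linear, fixes holomorphic functions, and satisfies
\[
e^{-2\varphi_1}\bar\p Tv=e^{-2\varphi_2}\bar\p v .
\]
Choose $w_l\in\mathcal V$, $0\le l\le L$, with uniformly bounded derivatives and with $\bar\p w_l=e^{2\varphi_2}\bar z^l$. Put
\[
w_{l,\zeta}=\sum_{i=0}^l\binom li(-\bar\zeta)^{l-i}w_i,\qquad m_l(\zeta)=(Tw_{l,\zeta}-w_{l,\zeta})(\zeta).
\]
Then $\bar\p w_{l,\zeta}=e^{2\varphi_2}(\bar z-\bar\zeta)^l$. Differentiation gives
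\[
\bar\p m_0=e^{2\varphi_1}-e^{2\varphi_2},\qquad\bar\p m_l=-l\,m_{l-1}\quad(l\ge1).
\]
The function $w_{L,\zeta}$ has the same $L$-jet at $\zeta$ as a holomorphic polynomial. So $|m_L|\le C\beta$ in $B_\varrho$. By interpolation, all $m_l$ and $\varphi_1-\varphi_2$ are $O(\beta^{1-\theta})$ in $C^2(B_\varrho)$. This gives the bound for $Q$.

For any $v\in\mathcal V$, the function $e^{-2\varphi_2}\bar\p v$ is antiholomorphic. So $v$ has the same $L$-jet at $\zeta$ as a combination of the $w_{l,\zeta}$, $l<L$, and a holomorphic polynomial, with coefficients $O(\|v\|)$. This gives the bound for $Tv-v$.
\end{proof}

Section \ref{s:loc} now shows that $P_1=P_2$ near $p$. The rest of Section \ref{s:cpt} applies without change. \qed

\section{The case of a complete manifold. Proof of Theorem \ref{t3}}\label{s:compl}

\begin{lem}\label{coer}
Under \emph{(A)}, one has $\|\omega\|_{H^1(K)}^2\le C_K\D(\omega)$ for every compact $K\subset M$ and all $\omega\in C_0^\infty(M^\circ)$.
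\end{lem}

\begin{proof}
Let $\chi\in C_0^\infty(M)$ equal $1$ near $K_0$, and put $K_1=\operatorname{supp}\chi$. Apply (A) to $(1-\chi)\omega$, and the Weitzenb\"ock formula to compactly supported multiples of $\omega$. This gives
\[
\|\omega\|_{H^1(K)}^2\le C_K\big(\D(\omega)+\|\omega\|_{L^2(K_1)}^2\big).
\]
Suppose that the last term is not bounded by a multiple of $\D(\omega)$. By Rellich's theorem we then obtain a non-zero $\omega\in H^1_{\rm loc}$ with $d\omega=\delta\omega=0$ and zero boundary values. Its extension by zero across a patch of $\p M$ is harmonic, which contradicts unique continuation.
\end{proof}

Hence the completion $\mathcal H$ of $C_0^\infty(M^\circ)$ in the norm $\D^{1/2}$ embeds in $H^1_{\rm loc}(M)$. Given boundary data, let $\omega_0$ be a smooth extension with compact support. The energy has a unique minimizer in $\omega_0+\mathcal H$. It is harmonic and smooth up to the boundary, and it is the form used in \eqref{DN}. The Riesz representation theorem in $\mathcal H$ also provides a symmetric Green's operator $G$. The form $Gf$ is smooth and vanishes on $\p M$, and $\Delta^{(k)}Gf=G\Delta^{(k)}f=f$ for $f\in C_0^\infty(M^\circ)$.

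Let us verify the sufficient conditions for (A) listed in the introduction. If (A) fails, there are forms in $C_0^\infty(M^\circ)$ with disjoint supports, unit $L^2$ norm, and energy tending to zero. Then $0$ is in the essential spectrum. Under the hypotheses of \cite{KLU}, the space $\mathcal H$ is the form domain used there, so the two definitions of \eqref{DN} agree. If the Weitzenb\"ock curvature is non-negative outside a compact set $K_0$ with non-empty interior, then $\D(\omega)\ge\|d|\omega|\|^2_{L^2}$ for $\omega\in C_0^\infty(M^\circ\setminus K_0)$. Poincar\'e's inequality then gives (A). This includes $k=0$ and $k=n$, where that curvature vanishes.

To prove Theorem \ref{t3}, compare $M_j$ with a compact submanifold that coincides with it near a given point of $\Gamma$. For data supported near that point, the difference of the two harmonic extensions has zero boundary values there. By Lemma \ref{coer} and boundary regularity, the difference of the localized maps \eqref{DN} sends $H^{1/2}$ to $C^\infty$. So the symbols of the two compact submanifolds agree, and the boundary determination results used above remain valid.

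The extensions $\widetilde M_j$ are complete. They satisfy (A), with $K_0$ enlarged to contain the cap, and hence have Green's operators. The only other use of compactness in Sections \ref{s:cpt} and \ref{s:2d} was the existence of the limit $p'$, and this follows from completeness. The proofs of Theorems \ref{t1} and \ref{t2} therefore apply. \qed

\end{document}
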